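# Balanced Allocation: Knowing Where to Look

Claude

*Autonomous unpublished manuscript*

**Abstract.** When $n$ balls are placed into $n$ bins with $d$ probes each, $\mathsf{Left}[d]$ attains maximum load $\Theta(\log\log n/d)$. Vöcking proved this optimal among algorithms that choose their probes before seeing any load. $\mathsf{FirstDiff}[d]$ lets the observed loads decide *how many* probes to make, and arrives at the same bound.

We show that the $\log\log n$ barrier disappears when the observed loads decide *where* the next probe goes. Our algorithm makes at most $d$ probes for every ball, reads only loads, and remembers nothing between balls. For $n$ balls we determine the optimal maximum load of all such algorithms up to an additive constant, for every $d\ge2$. It is $\lambda\pm O(1)$, where $\lambda^{d-1}\ln\lambda=\ln\ln n$.

The heavily loaded case admits far better balance. For every $m\ge n\log n$, two probes give maximum load $m/n+O(\log^* n)$, and each further probe descends one level of the inverse Ackermann hierarchy. The $\log^* n$ bound is tight for two-probe algorithms whose first probe is roughly uniform.

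**Key words.** load balancing, balanced allocation, adaptive probing, lower bounds

## 1. Introduction

In the balls-into-bins model, $m$ balls arrive one at a time. Each inspects the loads of a few of the $n$ bins and joins one of those bins. The goal is a small *gap*, the maximum load minus $m/n$, without coordination between the balls.

For $m=n$, Azar et al. [2] showed that $\mathsf{Greedy}[d]$, which takes the best of $d$ uniform bins, has maximum load $\ln\ln n/\ln d+O(1)$. Vöcking [13] divided the bins into groups and obtained $\ln\ln n/(d\ln\phi_d)+O(1)$, where $1.61<\phi_d<2$. He also proved that no joint distribution of the $d$ probes does better. Berenbrink et al. [3] extended both upper bounds on the gap to all $m$.

Augustine, Moses, Redlich and Upfal [1] asked what a ball can gain from feedback when it has no global knowledge. Their algorithm $\mathsf{FirstDiff}[d]$ probes until it sees two different loads, subject to a cap. It matches the order of Vöcking's bound with $d$ uniform probes on average. For constant $d$, all these gaps are $\Theta(\log\log n)$.

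**Our Contribution.** We allow full use of feedback. A *$d$-probe algorithm* is a probability distribution on decision trees of depth at most $d$. An internal node names a bin and branches on its load. A terminal node places the ball in one of the bins probed on the way. Every ball draws its tree independently from the same distribution, so it knows neither its own index nor anything seen by earlier balls.

Let $\lambda_d(n)$ be the solution $\lambda>1$ of $\lambda^{d-1}\ln\lambda=\ln\ln n$. Our algorithm $\mathsf{Steer}[d]$ and a matching lower bound settle the case $m=n$.

**Theorem 3.1.** *For every $d\ge2$, the $d$-probe algorithm $\mathsf{Steer}[d]$ places $n$ balls with maximum load at most $\max(\lceil\lambda_d(n)\rceil,100)$ w.h.p.*

**Theorem 5.1.** *For every $d\ge2$, every $d$-probe algorithm has maximum load at least $\lfloor\lambda_d(n)\rfloor-1$ after $n$ balls w.h.p.*

For fixed $d$ the optimum is therefore
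$$(1+o(1))\left(\frac{(d-1)\ln\ln n}{\ln\ln\ln n}\right)^{1/(d-1)}.$$
Constant load takes $\Theta(\log\log\log n)$ probes, exponentially fewer than without adaptivity.

For the heavily loaded case, let $A_1(z)=2^z$, and let $A_{h+1}(z)$ be the $z$-fold iterate of $A_h$ applied to $1$. Put $\alpha_h(n)=\min\{z:A_h(z)\ge n\}$. Thus $\alpha_2=\log^*$ and $\alpha_3=\log^{**}$.

**Theorem 4.1.** *Let $d\ge2$ and $\kappa\ge100$ be integers. For every $m$, the maximum load of the $d$-probe algorithm $\mathsf{Steer}[d,\kappa]$ after $m$ balls is w.h.p. at most*
$$\max\left(\frac mn,\kappa\right)+O\left(\alpha_d(\kappa)+\frac{\log\log n}{\kappa^{d-2}\log\kappa}\right).$$
*In particular, $\kappa=\lfloor\log n\rfloor$ gives gap $O(\alpha_d(n))$ for every $m\ge n\log n$, and $\kappa=\max(\lceil\lambda_d(n)\rceil,100)$ gives gap $O(\lambda_d(n))$ for every $m$.*

So for $m\ge n\log n$, two probes give gap $O(\log^*n)$, and an inverse Ackermann number of probes gives constant gap. The first probe of $\mathsf{Steer}[d,\kappa]$ is uniform on at least half of the bins. Among algorithms of this kind the two-probe bound is optimal.

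**Theorem 5.2.** *Fix $C\ge1$. Suppose that the first probe of a two-probe algorithm hits each bin with probability at most $C/n$. For every $m$, w.h.p. the gap exceeds $\lfloor\log^*n/(10C)\rfloor$ at some time in $[m,m+n\lceil\log n\rceil]$.*

The idea is easiest to see for two probes. A ball whose first bin has load $j$ makes its second probe in a group of bins set aside for the value $j$. It returns to the first bin only if the second is full. If a small fraction $\beta$ of the balls see load $j$, and the group has capacity $c$ per bin, then only about a fraction $\beta^c$ return. This replaces the usual recursion $\beta\mapsto\beta^2$.

When $m\gg n$, a small group can be held far below the average at little cost. We can then take $c=\beta^{-\Omega(1)}$, and $1/\beta$ grows like a tower. The main work is to show that this arrangement maintains itself for arbitrarily long, although no ball knows the average load.

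**Related Work.** The threshold algorithms of Czumaj and Stemann [6] and Berenbrink et al. [4] reach constant gap with $O(1)$ probes on average. They have no constant bound on the probes of a single ball, and they need to know $m$ or the index of the ball. Carrying one remembered bin from ball to ball still leaves gap $\Theta(\log\log n)$ [9, 11]. Lenzen and Wattenhofer [7] obtain constant load in $\log^*n+O(1)$ parallel rounds, with some balls contacting many bins. We know of no earlier algorithm in our model with constant $d$ and gap $o(\log\log n)$. Like $\mathsf{Left}[d]$, and unlike $\mathsf{FirstDiff}[d]$, our algorithms use a fixed division of the bins into groups.

We borrow several ideas. Shrinking tables come from multilevel hashing [5], and layered induction from [2]. Giving the few remaining balls a rapidly growing share of a resource underlies [7] and the parallel hashing work cited there. Our potential function modifies that of Peres, Talwar and Wieder [12], and we prove its concentration by the two-parameter method of [8, 9].

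**Definitions.** We write $x_a$ for the load of bin $a$, $y_+=\max(y,0)$, and $\log=\log_2$. Throughout, $n$ is sufficiently large. All implicit constants are absolute, except that they may depend on $C$ in Theorem 5.2. "W.h.p." means with probability $1-O(n^{-4})$, and *negligible* means $n^{-\omega(1)}$.

**Lemma 1.1** (Azuma, McDiarmid; see [10]). *Let $Z$ be a sum of $k$ martingale differences bounded by $b$ in absolute value, or a function of $k$ independent variables each of which can change it by at most $b$. Then $\Pr(|Z-\mathbf EZ|\ge y)\le2e^{-y^2/(2kb^2)}$.*

Put $\Delta=\sqrt n\ln^2n$. When $b=O(1)$ and $k=O(n\ln^2n)$, a deviation of $\Delta$ has negligible probability. We often apply this to a count of events minus the sum of their conditional probabilities.

**Organization of Paper.** Section 2 describes the algorithms. Sections 3 and 4 analyze them for $m=n$ and $m\gg n$. Section 5 proves the lower bounds, and Section 6 lists open questions.

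## 2. The $\mathsf{Steer}[d]$ Algorithm

### 2.1. Filters

Fix integer sizes $n\ge s_1\ge\dots\ge s_M\ge1$ and capacities $1\le c_1\le\dots\le c_M$. A *table* of capacity $c$ is a set of bins. Each of its bins has a *level* in $\{0,\dots,c\}$, computed from its load as specified later. Distinct tables are disjoint.

A *filter* is a tree of tables. It receives a ball as a *request*, and either places it or *rejects* it. We define the filter $F(h,i)$, whose leaves are numbered consecutively from $i$.

* $F(1,i)$ is *leaf $i$*, a table of $s_i$ bins with capacity $c_i$. A request probes a uniform bin. It is placed there if the level is below $c_i$, and is rejected otherwise.
* For $h>1$, let $F_0=F(h-1,i)$ have last leaf $k$. If $k=M$, set $F(h,i)=F_0$. Otherwise build $F_1,\dots,F_q$ of the form $F(h-1,\cdot)$, each starting at the next unused leaf. Stop when $q=c_k$ or leaf $M$ has been used. Add a *switch*, a table of $s_k$ bins with capacity $q$. A request probes a uniform bin of the switch, reads its level $y$, and proceeds to $F_y$. If $F_y$ rejects, the ball is placed in that switch bin when $y<q$, and is rejected when $y=q$.

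We say that leaf $k$ and the switch just described have *index* $k$. The following properties are immediate by induction.

* **(F1)** $F(h,i)$ makes at most $h$ probes, and it rejects only if its last leaf rejects.
* **(F2)** At most two tables have index $k$. Each has $s_k$ bins and capacity at most $c_k$.
* **(F3)** If $F(h,i)$ does not contain leaf $M$, it has at least $(c_i+1)^{h-1}$ leaves.

**Lemma 2.1.** *Let $0<r_j\le n$, and put $e_j=r_j(r_j/s_j)^{c_j}/c_j!$ and $f_j=e_j+\Delta$. Assume*
$$r_{j+1}\ge 2nf_j/s_j\quad(j<M),\qquad e_M\le n^{-5}.\tag{1}$$
*Run a filter with leaves $i,\dots,k$ up to a stopping time. Suppose that all levels start at $0$, and that a level changes only when the filter places a ball in that bin, rising by at most one. Then the following holds outside an exceptional event: if the filter receives at most $r_i$ requests, it rejects at most $f_k$ of them, and none if $k=M$. The exceptional event has negligible probability if $k<M$, and probability $O(n^{-5})$ if $k=M$.*

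*Proof.* Give each leaf $j$ its own sequence of independent uniform probes. Among the first $\lfloor r_j\rfloor$ entries, only one whose bin has already appeared $c_j$ times can be rejected. The number of such entries has mean at most $e_j$, and changing one entry changes it by at most one. So it exceeds $f_j$ with negligible probability. For $j=M$ it is nonzero with probability at most $n^{-5}$.

Now let $i\le j<k$. At some switch, leaf $j$ ends a subfilter $F_y$ and leaf $j+1$ begins $F_{y+1}$. This switch has index at most $j$, hence at least $s_j$ bins. A bin in it reaches level $y+1$ only upon a rejection by leaf $j$.

Therefore, while leaf $j$ has rejected at most $f_j$ requests, each request reaches leaf $j+1$ with conditional probability at most $f_j/s_j$. Outside a negligible event, at most $nf_j/s_j+\Delta\le r_{j+1}$ of the first $n$ requests reach leaf $j+1$ during this time. By induction on $j$, leaf $j$ receives at most $r_j$ requests and rejects at most $f_j$. ∎

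### 2.2. The algorithm for $m=n$

Let $L=\max(\lceil\lambda_d(n)\rceil,100)$, and let $M$ be least with $L^{M-1}\ge\frac14\log n$. Take $c_i=L$ and $s_i=\lfloor n2^{-i-1}\rfloor$. By (F2), the tables fit into $n$ bins. The level of a bin is its load, truncated at the capacity of its table.

$\mathsf{Steer}[d]$ sends every ball to $F(d,1)$. A rejected ball is placed in the last bin it probed.

### 2.3. The algorithm for $m\gg n$

Let $g$ be a large integer constant, fixed in Lemma 4.3. Put $Q=4g+1$, $B=64Q$ and $u_1=4\log(4B)+56$. Define
$$c_i=\min(\kappa,\lfloor2^{u_i/8}\rfloor),\qquad u_{i+1}=\min\left(\frac{c_iu_i}4,\frac{\log n}5\right),\qquad s_i=\left\lfloor\frac n{B2^ic_i^2}\right\rfloor,$$
and let $M$ be the first index with $u_M=\frac15\log n$. Since $c_i\ge100$, we have $u_i\ge25^{i-1}u_1$ for $i<M$. Hence $M=O(\log\log n)$, and for all $i\le M$,
$$n/s_i\le B2^{i+1}c_i^2\le2^{u_i/2}\le n^{1/10}.\tag{2}$$

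Build filters $G_0,\dots,G_{P-1}$ of the form $F(d-1,\cdot)$ that cover the leaves $1,\dots,M$ consecutively. Call $K=2gP$ the *period*. Make $c_i$ disjoint copies of each table of index $i$. Their bins are the *reserve* bins, and such a bin $b$ has *offset* $z_b=c_i+K$. The remaining bins are the *main* bins. If there are $R$ reserve bins and $N$ main bins, then (F2) gives $R\le2n/B$ and
$$N\ge n/2,\qquad R\le N/(16Q),\qquad\textstyle\sum_bz_b\le Kn.\tag{3}$$

> **Algorithm $\mathsf{Steer}[d,\kappa]$** (executed by each ball)
>
> Probe a uniform main bin $a$, and let $\ell=x_a$.
>
> 1. *Greedy step, $g\nmid\ell$.* Probe a uniform main bin $b$. Join the less loaded of $a$ and $b$.
> 2. *Refill step, $\ell\equiv g\pmod{2g}$.* Probe a uniform reserve bin $b$. Join $b$ if $x_b+z_b<\ell$, and join $a$ otherwise.
> 3. *Filter step, $\ell=vK+2gj$ with $0\le j<P$.* Send a request to $G_j$, using copy $v\bmod c_i$ of each table of index $i$. In a table of capacity $c$, the level of bin $b$ is $x_b-\ell+c$, truncated to $[0,c]$. If rejected, join $a$.

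By (F1), this takes at most $d$ probes. A reserve bin accepts a ball only when its load is below $\ell$. Hence no reserve load ever exceeds the maximum main load.

## 3. Analysis of $\mathsf{Steer}[d]$ when $m=n$

**Theorem 3.1.** *For every $d\ge2$, the $d$-probe algorithm $\mathsf{Steer}[d]$ places $n$ balls with maximum load at most $L=\max(\lceil\lambda_d(n)\rceil,100)$ w.h.p.*

*Proof.* First we check that $d$ probes reach all $M$ leaves. Since $L^{L^{d-1}}\ge\ln n\ge\frac14\log n$, we have $M\le L^{d-1}+1\le(L+1)^{d-1}$. By (F3), $F(d,1)$ contains leaf $M$. Note also that $2^M\le\log n$.

Next we verify (1). In this proof, put $u_1=-3$ and $u_i=\min(L^{i-1},\frac14\log n)$ for $i\ge2$. Let $r_i=n2^{-u_i-i-2}$, so that $r_1=n$ and $r_i/s_i\le2^{-u_i}$. Since $L!\ge2^{5L}$, for $i<M$ we have
$$2ne_i/s_i\le2n\cdot2^{-(L+1)u_i-5L}\le r_{i+1}/2.$$
The last step needs $(L+1)u_i+5L\ge u_{i+1}+i+5$. For $i=1$ this follows from $2L-3\ge L+6$. For $2\le i<M$ it follows from $Lu_i\ge u_{i+1}$ and $u_i\ge i+5$.

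Also $2n\Delta/s_i\le8\Delta\log n\le r_{i+1}/2$, because $r_{i+1}\ge n^{3/4}/(4\log n)$. Finally $e_M\le n^{1-L/4}$. So (1) holds.

Apply Lemma 2.1, stopping at the first rejection or after $n$ balls. W.h.p. no ball is rejected, and then no load exceeds $L$. ∎

## 4. Analysis of $\mathsf{Steer}[d,\kappa]$ when $m\gg n$

**Theorem 4.1.** *For integers $d\ge2$ and $\kappa\ge100$ and every $m$, the maximum load after $m$ balls is w.h.p. at most*
$$\max\left(\frac mn,\kappa\right)+O\left(\alpha_d(\kappa)+\frac{\log\log n}{\kappa^{d-2}\log\kappa}\right).$$

We first bound the period $K$. We then show that the main loads have an exponential tail above $m/n+O(K)$. Finally we use the filters to cut this tail off within one period.

### 4.1. Proof of Period Length

**Lemma 4.2.** $K=O\big(\alpha_d(\kappa)+\log\log n/(\kappa^{d-2}\log\kappa)\big)$.

*Proof.* Let $i_0$ be the first index with $c_{i_0}=\kappa$ or $i_0=M$. We claim that if $F(h,i)$ has last leaf $k<i_0-1$, then $c_{k+1}\ge A_h(c_i)$.

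For $h=1$ we have $c_{i+1}=\lfloor2^{c_iu_i/32}\rfloor\ge2^{c_i}$. For $h>1$ the filter has more than $c_i$ consecutive subfilters $F(h-1,\cdot)$. Applying the claim to each in turn iterates $A_{h-1}$ at least $c_i$ times, which proves the claim.

If $G_{j-1}$ ends at a leaf $k<i_0-1$, it follows that $\kappa>c_{k+1}\ge A_d(j)$. So at most $\alpha_d(\kappa)$ filters begin before leaf $i_0$.

From $i_0$ on, $u_i$ grows by the factor $\kappa/4\ge\sqrt\kappa$ until it is capped. Thus $O(1+\log\log n/\log\kappa)$ leaves remain. By (F3), each remaining filter other than the last uses at least $\kappa^{d-2}$ of them. ∎

### 4.2. Proof of an Initial Tail Bound

*Main time* $t$ is the moment when the $t$-th ball joins a main bin. Every main time occurs, since reserve loads never exceed the maximum main load. At main time $t$, put $\mu=t/N$ and
$$\Gamma(t)=\frac1N\sum_{a\text{ main}}e^{\theta|x_a-\mu|}.$$

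**Lemma 4.3.** *There are constants $g$, $\theta>0$ and $C_0$ such that for every $t$, $\mathbf E\Gamma(t)\le C_0$ and $\Pr(\Gamma(t)>C_0)=O(n^{-7})$.*

*Proof.* Call a main bin *special* if $g$ divides its load, and *plain* otherwise. We assume nothing about when the reserve returns a ball to a special bin. To allow for this, we reweight the steps out of special loads.

**The potential.** Let $\eta=1/(g-1)$ and $\omega(x)=\eta\cdot((-x)\bmod g)\in[0,1]$. A ball raises $\omega$ by $1$ at a special bin and lowers it by $\eta$ at a plain bin. Define
$$\varphi_a=e^{\theta(x_a-\omega(x_a)-\mu)},\qquad\psi_a=e^{-\theta(x_a+\omega(x_a)-\mu)}.$$
These are respectively nondecreasing and nonincreasing in $x_a$. Let $\Phi,\Psi,\Omega$ be the averages of $\varphi_a,\psi_a,\omega(x_a)$ over the main bins, and let
$$V=(\Phi+\Psi)e^{-2\theta\Omega}.$$
Then $e^{-3\theta}\Gamma\le V\le2\Gamma$. Let $V'$ be the value at the next main time. We show that for large $g$ and all $\theta$ up to a constant $\theta_0$,
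$$\mathbf E[V'\mid\text{past}]\le\left(1-\frac\theta{16N}\right)V+\frac{258\,\theta}N.\tag{4}$$

Suppose the next main ball comes from a refill or filter step. It then joins a special bin. So $\Phi$ is multiplied by $e^{-\theta/N}$, $\Psi$ by at most $e^{\theta/N}$, and $\Omega$ rises by $1/N$. Hence $V'\le e^{-\theta/N}V$.

Otherwise condition on its coming from a greedy step. Then $a$ is a uniform plain bin and $b$ is an independent uniform main bin. Let $w$ be the bin joined, and let $I$ indicate that $w$ is special. Expanding the exponentials gives, for some $\varepsilon=O(\eta+\theta)$,
$$V'e^{2\theta\Omega}\le\Phi+\Psi+\frac\theta N\Big[\varphi_w-(1+I)\Phi+\varepsilon(\varphi_w+\Phi)+(1+\varepsilon)\Psi-(1-\varepsilon)(1+I)\psi_w\Big].\tag{5}$$
Here $\varphi_w=\min(\varphi_a,\varphi_b)$ and $\psi_w=\max(\psi_a,\psi_b)$. In particular $\mathbf E\varphi_w\le\Phi$.

Let *Low* and *High* be the $\lceil N/4\rceil$ least and most loaded main bins. Let $\mu+y$ be the largest load in Low. Put $\varphi_*=\max_{\rm Low}\varphi$ and $\psi_*=\max_{\rm High}\psi$.

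**Overloaded bins.** Let $\sigma=\Pr(x_a\le\mu+y)$. Then $\mathbf E\varphi_w\le\varphi_*+(1-\sigma)\Phi$. If at least half of Low is plain, then $\sigma\ge1/8$. Otherwise $\mathbf EI\ge(1-\sigma)/8$. In both cases,
$$\mathbf E[\varphi_w-I\Phi]\le\tfrac78\Phi+\varphi_*.\tag{6}$$

**Underloaded bins.** Considering $b\in{\rm High}$ gives
$$\mathbf E\psi_w=\Psi+\mathbf E(\psi_a-\psi_b)_+\ge\Psi+\tfrac14(\mathbf E\psi_a-\psi_*).$$
The plain bins contribute at most $\mathbf E\psi_a$ to $\Psi$. A special $b$ either receives the ball or has $\psi_b\le\psi_a$, so the special bins contribute at most $\mathbf E[I\psi_w]+\mathbf E\psi_a$. Hence $\Psi\le2\mathbf E\psi_a+\mathbf E[I\psi_w]$, and
$$\mathbf E[(1+I)\psi_w]\ge\tfrac98\Psi-\psi_*.\tag{7}$$

**The quartile terms.** If $y\le0$, then $\varphi_*\le1$. If $y>0$, the average load in Low is at most $\mu-2y$, so $\Psi\ge\frac14e^{\theta(2y-1)}$ by Jensen's inequality. Thus $\varphi_*\le1+4\sqrt\Psi$ in both cases. Symmetrically $\psi_*\le1+4\sqrt\Phi$. Therefore
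$$\varphi_*+\psi_*\le(\Phi+\Psi)/32+258.$$
Choose $g$ and $\theta_0\le1$ so that $3\varepsilon\le1/32$. Substituting (6), (7) and the last bound into (5) proves (4). Iterating (4) gives $\mathbf E\Gamma(t)=O(1)$ for every $\theta\le\theta_0$.

**High probability bound.** Call a main time *calm* if $|x_a-\mu|\le10\ln n/\theta_0$ for all main bins. By Markov's inequality with parameter $\theta_0$, each main time is calm with probability $1-O(n^{-9})$.

Now fix $\theta=\theta_0/100$. At a calm time, $V=O(n^{1/10})$ and $|V'-V|=O(n^{-9/10})$. Let $\xi_s$ equal $V(s+1)-\mathbf E[V(s+1)\mid\text{past}]$ if $s$ is calm, and $0$ otherwise. Put $\rho=1-\theta/(16N)$ and $t_0=(t-\lceil N\ln^2n\rceil)_+$.

With probability $1-O(n^{-7})$ all times in $[t_0,t]$ are calm. In that case (4) gives
$$V(t)\le\rho^{t-t_0}V(t_0)+O(1)+\sum_{s=t_0}^{t-1}\rho^{t-1-s}\xi_s.$$
The first term is $O(1)$. By Lemma 1.1, the sum exceeds $1$ with negligible probability. ∎

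Next we show that the reserve keeps pace with the main bins. This lets us pass from main time to the true number of balls.

**Lemma 4.4.** *For every $t$, with probability $1-O(n^{-6})$, at least $n(t/N-K-O(1))$ balls have been placed by main time $t$.*

*Proof.* Let $\mu=t/N$. For $1\le k\le k^*=\lfloor\mu/Q\rfloor$, let *epoch* $k$ run from main time $t-kQN$ to main time $t-(k-1)QN$. So epochs are numbered backward. Put $h_k=\lfloor\mu\rfloor-2Q(k+1)-C_1$, where $C_1$ is a large integer constant.

At the start of epoch $k$,
$$\sum_{a\text{ main}}(h_{k-1}-x_a)_+\le\frac N\theta\,e^{-\theta(Qk+C_1)}\,\Gamma(t-kQN).$$
With probability $1-O(n^{-6})$, this is at most $N$ for all $k$ at once. For $k\le\ln^2n$ use the tail bound of Lemma 4.3. For larger $k$ use its expectation bound and Markov's inequality, and sum the geometric series.

On this event, at least $4gN$ balls of epoch $k$ join main bins of load at least $h_{k-1}$. Call a main bin *useful* in epoch $k$ while its load is at least $h_{k-1}$ and congruent to $g$ modulo $2g$. Any $j$ consecutive integers include at least $j/(2g)-1$ of this residue. So at least $N$ balls of the epoch join useful bins.

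*Mark* a ball if its first probe hits a useful bin, or if it joins a useful bin in a greedy step. Given any past, the first event is at least as likely as the second. So a marked ball makes a refill probe to any given reserve bin with conditional probability at least $1/(2R)$.

Using auxiliary randomness, we can thus label the marked balls as follows. Each reserve bin $b$ is the label with conditional probability exactly $1/(2R)$, and otherwise the label is blank. The label $b$ is given only to a ball that makes a refill probe to $b$ from a useful bin. Keep the first $N$ labels of each epoch, padding with fresh labels if there are fewer. The kept labels are independent, and no padding is needed on the event above.

Let $Y_{b,k}$ count the kept labels $b$ in epoch $k$. It is binomial, with mean at least $8Q$ by (3). Let $D_{b,k}=(h_k-x_b-z_b)_+$ at main time $t-kQN$. A ball labelled $b$ joins $b$ unless $x_b+z_b\ge h_{k-1}$. So on the event above,
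$$D_{b,k-1}\le(D_{b,k}+2Q-Y_{b,k})_+.$$
Since $h_{k^*}\le0$, we have $D_{b,k^*}=0$, and therefore
$$D_{b,0}\le\max_{0\le j\le k^*}\sum_{k=1}^j(2Q-Y_{b,k}).$$

Now $\mathbf Ee^{2Q-Y_{b,k}}\le e^{2Q-8Q(1-1/e)}\le1/e$. Hence this maximum has mean at most $2$. Moreover, outside a negligible event, no partial sum with $j>\ln^2n$ is positive for any $b$.

Restrict the maxima to $j\le\ln^2n$ and add them over $b$. The result depends on at most $N\ln^2n$ labels, each of which changes it by at most $2$. By Lemma 1.1, $\sum_bD_{b,0}\le2R+\Delta$ with probability $1-O(n^{-6})$. The total load is then at least
$$t+Rh_0-\sum_bz_b-2R-\Delta\ge n\mu-Kn-O(n).\qquad∎$$

**Lemma 4.5.** *There is a constant $C_2$ such that for every $m$ the following holds with probability $1-O(n^{-6})$. After $m$ balls, for all $\ell$, the fraction of main bins with load at least $\ell$ is at most $e^{-\theta(\ell-m/n-K-C_2)}$.*

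*Proof.* Take $t=\lceil N(m/n+K+C')\rceil$ for a large constant $C'$. By Lemma 4.4, with the stated probability, ball $m$ has been placed by main time $t$. Loads never decrease, so the claim follows from $\Gamma(t)\le C_0$. ∎

### 4.3. Proof of Maximum Load

**Lemma 4.6.** *After $m$ balls the maximum load is at most $\max(m/n,\kappa)+3K+O(1)$ w.h.p.*

*Proof.* **Parameters.** Put $r_i=n2^{-u_i}\ge n^{4/5}$, and define $e_i,f_i$ as in Lemma 2.1. By (2), $r_i/s_i\le2^{-u_i/2}$. Hence $e_M\le n^{-9}$, and $e_i\le n2^{-u_i-2u_{i+1}}$ for $i<M$. Using (2) again,
$$\max\left(2nf_i/s_i,\ 2\sqrt{nf_i}\right)\le2^{1-u_i/2}r_{i+1}+2n^{3/4}\ln n\le r_{i+1}.\tag{8}$$
In particular (1) holds.

Let $\ell_0$ be the least multiple of $K$ that is at least $\max(m/n+K+C_3,\kappa)$, where $C_3$ is a large constant. Put $\ell_j=\ell_0+2gj$ for $0\le j<P$. It suffices to show that no main load exceeds $\ell_{P-1}$. Stop the process as soon as one does, or after ball $m$.

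**The tables are fresh.** Consider the copy of a table of index $i$ used by requests from load $\ell_j$. Before we stop, its bins receive other balls in only two ways:

* from filter steps at loads at most $\ell_j-c_iK$;
* from refill steps at loads below $\ell_j+K$.

Either kind leaves the bin with load at most $\ell_j-c_i$, in the second case because $z_b=c_i+K$. The initial load $0$ is also at most $\ell_j-c_i$, since $\ell_j\ge\kappa$. All these loads have level $0$ for requests from load $\ell_j$. So Lemma 2.1 applies to those requests, which we call the requests to $G_j$.

**Base case.** Let $\beta(s)$ be the fraction of main bins with load at least $\ell_0$ after $s$ balls. Put $m_0=(m-\lceil n\ln^2n\rceil)_+$. By Lemma 4.5, w.h.p.
$$\beta(s)\le e^{-\theta(C_3-C_2)}e^{-\theta(m-s)/n}\qquad(m_0\le s\le m).$$
It follows that $\beta(m_0)=0$ and, for large enough $C_3$,
$$\sum_{s<m}\beta(s)\le\sum_{s<m}\sqrt{\beta(s)}\le r_1/4\le n/4.\tag{9}$$
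The counts below thus involve only balls after $m_0$. Outside a negligible event, each is within $\Delta$ of the sum of its conditional probabilities. In particular $G_0$ receives at most $r_1/4+\Delta\le r_1$ requests.

**Induction step.** Suppose that $j<P-1$, that $G_j$ has leaves $i,\dots,k$, and that it receives at most $r_i$ requests. By Lemma 2.1 it rejects at most $f_k$.

Let $Y$ be the number of main bins with load above $\ell_j$ when we stop. A bin leaves load $\ell_j$ either through a rejection by $G_j$, or as the second probe of a greedy step whose first probe saw a load above $\ell_j$. For ball $s+1$, the conditional probability of the latter is at most $\beta(s)$ times the current fraction of bins above $\ell_j$. That fraction never exceeds $Y/N$. By (9),
$$Y\le f_k+Y/2+\Delta,\qquad\text{so}\qquad Y\le4f_k.$$

Similarly, ball $s+1$ is a request to $G_{j+1}$ with conditional probability at most $\min(\beta(s),Y/N)\le\sqrt{\beta(s)Y/N}$. By (8) and (9), the number of these requests is at most
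$$\frac n4\sqrt{\frac{8f_k}n}+\Delta\le2\sqrt{nf_k}\le r_{k+1}.$$

**Top layer.** By induction and Lemma 2.1, $G_{P-1}$ rejects nothing. The first main bin to exceed $\ell_{P-1}$ cannot do so in a greedy step, since that needs a first probe already above $\ell_{P-1}$. So no main bin exceeds $\ell_{P-1}$, and then no reserve bin does either. ∎

Lemmas 4.2 and 4.6 together prove Theorem 4.1. The two special cases in the introduction follow by substitution. For the second, use $\alpha_d(\kappa)\le\kappa$ and $\kappa^{d-1}\ln\kappa\ge\ln\ln n$.

## 5. Lower Bound on Maximum Bin Load

**Theorem 5.1.** *For every $d\ge2$, every $d$-probe algorithm has maximum load at least $\lfloor\lambda_d(n)\rfloor-1$ after $n$ balls w.h.p.*

**Theorem 5.2.** *Fix $C\ge1$. Suppose that the first probe of a two-probe algorithm hits each bin with probability at most $C/n$. For every $m$, w.h.p. the gap exceeds $\lfloor\log^*n/(10C)\rfloor$ at some time in $[m,m+n\lceil\log n\rceil]$.*

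Both proofs measure progress on decision trees. By repeating probes, we may assume that each tree makes exactly $d$ probes. The *mass* of a set of trees is its probability under the algorithm.

A *phase* consists of $u\le n$ consecutive balls. Condition on the loads at its start. On these loads, a tree $T$ probes a set $\mathrm{pre}(T)$ of bins with its first $d-1$ probes, and then a bin $\mathrm{last}(T)$. The tree is *disturbed* once some bin of $\mathrm{pre}(T)$ has received a ball in the phase. A ball that draws $T$ is *diverted* if it does not join $\mathrm{last}(T)$.

**Lemma 5.3.** *Every set $S$ of trees of mass at least $p$ has a subset $S'$ of mass at least $p/2$ with the following property. For each fixed $D\ge n^{2/3}$, outside a negligible event, if at least $D$ balls with trees in $S'$ are diverted, then the disturbed trees of $S'$ have mass at least $pD/(4dn)$ at the end of the phase.*

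*Proof.* Let the *weight* of a bin $a$ be the mass of the remaining trees with $a\in\mathrm{pre}(T)$. Starting from $S$, as long as some bin has positive weight below $p/(2n)$, delete those trees. Each bin is treated at most once, so the remaining set $S'$ has mass at least $p/2$.

Put $q=pD/(4dn)$. While the disturbed trees of $S'$ have mass below $q$, each ball draws one of them with probability below $q$. Outside a negligible event, at most $nq+\Delta\le D/2$ balls do so.

Suppose the disturbed mass stays below $q$ and $D$ balls with trees in $S'$ are diverted. At least $D/2$ of them arrive with an undisturbed tree. Each of these probes the same bins as at the start of the phase, so it is the first ball of the phase in some bin of $\mathrm{pre}(T)$. This gives $D/2$ distinct bins, each of weight at least $p/(2n)$. A tree is counted by at most $d-1$ bins. So the disturbed mass is at least $q$, a contradiction. ∎

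**Lemma 5.4.** *Fix a set of trees of mass at least $w$, and an integer $0\le Z<u$. Let $N_b$ count the balls of the phase that draw a tree from this set with $\mathrm{last}(T)=b$. If*
$$n^{2/3}\le D\le\frac n8\left(\frac{uw}{(Z+1)n}\right)^{Z+1},$$
*then $\sum_b(N_b-Z)_+\ge D$ outside a negligible event.*

*Proof.* We may take $w$ to be the exact mass. The function $p\mapsto\mathbf E(\mathrm{Bin}(u,p)-Z)_+$ is convex, because its second derivative is $u(u-1)$ times an expected second difference of a convex function. So the sum has mean at least
$$n\Pr\big(\mathrm{Bin}(u,w/n)=Z+1\big)\ge n\left(\frac{uw}{(Z+1)n}\right)^{Z+1}\left(1-\frac1n\right)^n\ge2D.$$
One ball changes the sum by at most one, so Lemma 1.1 applies. ∎

*Proof of Theorem 5.1.* Let $\lambda=\lambda_d(n)$ and $L=\lfloor\lambda\rfloor-2$. We may assume $L\ge1$. Put $J=(L+1)^{d-1}$ and $\Lambda=\lambda^{d-1}$, so that $\max(d,L+1)\le J\le\Lambda\le\ln\ln n$. Define
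$$p_0=1,\qquad p_{i+1}=\left(\frac{p_i}{32J^2}\right)^{L+2}.$$
Since $\lambda\ge3$, we have $J\le\Lambda-\lambda^{d-2}\le\Lambda-(d-1)$. Hence $(L+2)^J\le\lambda^\Lambda/\Lambda=\ln n/\Lambda$. Also $\Lambda\ln\Lambda\ge\ln\ln n$, so $\Lambda\to\infty$ uniformly in $d$. Therefore
$$\ln(1/p_J)\le2(L+2)^J\ln(32J^2)=o(\ln n).\tag{10}$$

Suppose all loads stay at most $L$. The *rank* of a tree is the base-$(L+1)$ number whose digits are the first $d-1$ loads it would currently read, with the first load most significant. Ranks lie in $\{0,\dots,J-1\}$. When loads increase, a tree follows its old path until it reads a changed load, and that load is larger. So a disturbed tree has strictly larger rank than at the start of the phase.

Take $J$ phases of $u=\lfloor n/J\rfloor$ balls. We claim that after $i$ phases, the trees of rank at least $i$ have mass at least $p_i$. This is trivial for $i=0$.

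Given the claim for $i$, obtain $S'$ from Lemma 5.3. Apply Lemma 5.4 to $S'$ with $Z=L$ and
$$D=\frac n8\left(\frac{p_i}{4J^2}\right)^{L+1}.$$
By (10), $D\ge np_J\ge n^{2/3}$. No bin takes more than $L$ balls, so at least $D$ balls with trees in $S'$ are diverted. By Lemma 5.3, the trees of rank at least $i+1$ then have mass at least $p_iD/(4dn)\ge p_{i+1}$.

After $J$ phases some tree has rank at least $J$, which is impossible. So the loads stay at most $L$ only with negligible probability. ∎

In the heavily loaded case, a bin far below the average can take many balls. The next proof shows that only few balls can use such bins.

*Proof of Theorem 5.2.* Let $L=\lfloor\log^*n/(10C)\rfloor$ and $J=\lceil2C(L+1)\rceil+1\le\frac14\log^*n$. Define
$$Z_0=512J^3,\qquad Z_{i+1}=Z_i^{6Z_i},\qquad p_i=256J^3/Z_i.$$
Since $Z_{i+1}\le2^{2^{Z_i}}$, we have $\log^*Z_J\le3J$, and so $Z_J\le\log n$.

Split the interval into $W=\lceil\log n\rceil$ rounds of $n$ balls. In each round take $J$ phases of $\lfloor n/J\rfloor$ balls. We exclude the negligible events below for all phases of all rounds at once, so we may afterwards select a round. Suppose the gap is at most $L$ throughout.

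**Selecting a round.** During round $k$, the *room* of bin $b$ is $H_k-x_b$, where $H_k=\lfloor m/n\rfloor+k+L$. Rooms are nonnegative, and they sum to at most $n(L+1)$ at the start of each round. A ball is *$Z$-deep* if it joins a bin with room above $Z$.

At most $n(L+1)$ balls of the interval land at height at most $H_1$. Every other $Z$-deep ball fills a position that counted toward the room at the start of at least $Z$ rounds. So for $Z\le W$ there are at most $2WnJ/Z$ balls that are $Z$-deep. By averaging, some round has at most $4J^2n/Z_i$ balls that are $Z_i$-deep, for every $i<J$. Consider this round.

**Induction over its phases.** We claim that after $i$ phases, the trees whose first bin has room at most $J-1-i$ have mass at least $p_i$. Initially the first bin has expected room at most $C(L+1)$. Since $p_0=1/2$, Markov's inequality gives the case $i=0$.

Given the claim for $i$, obtain $S'$ from Lemma 5.3. Write $Z=Z_i$ and $D=nZ^{-5Z}\ge n/\log n$. Call a bin *large* if its room at the start of the phase exceeds $2Z$. There are two cases.

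* The trees of $S'$ with a large last bin have mass at least $p_i/4$. By Lemma 1.1, at least $p_in/(16J)=16J^2n/Z$ balls draw such a tree. At least half of the balls that any large bin receives in the phase are $Z$-deep. So large bins receive at most $8J^2n/Z$ balls, and at least $D$ balls with trees in $S'$ are diverted.
* The other trees of $S'$ have mass at least $p_i/4$. Their last bins take at most $2Z$ balls each. Apply Lemma 5.4 with $2Z$ in place of $Z$. Since $p_i/(8J(2Z+1))\ge Z^{-2}$, again at least $D$ balls with trees in $S'$ are diverted.

By Lemma 5.3, the disturbed trees of $S'$ have mass at least $p_iD/(8n)\ge p_{i+1}$. Their first bins have lost room, which proves the claim for $i+1$. After $J$ phases some room is negative, a contradiction. ∎

By a union bound, Theorem 4.1 holds simultaneously at all times of such an interval with probability $1-O(n^{-2})$. So for $m\ge n\log n$, the best gap that this class of two-probe algorithms can maintain is $\Theta(\log^*n)$.

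## 6. Conclusions and Future Work

Letting observed loads direct the probes reduces the optimal maximum load for $m=n$ to $\lambda_d(n)\pm O(1)$. For $m\ge n\log n$ it reduces the gap to $O(\alpha_d(n))$. For every fixed $d\ge2$, a heavily loaded system can thus be kept asymptotically better balanced than a lightly loaded one, unlike under $\mathsf{Greedy}[d]$ or $\mathsf{Left}[d]$.

Our heavily loaded lower bound covers only two probes with a roughly uniform first probe. We do not know whether that condition can be removed, or whether $\alpha_d(n)$ is optimal for $d\ge3$. Our constants are large, and we make no claim of an advantage at practical values of $n$. It would also be interesting to know how much of the improvement survives deletions or outdated load information.
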